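# Dimension reduction in $\ell_p$: no polylogarithmic bound unless $p=2$, and $n^{O(1/D)}$ dimensions for $p=1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<p<\infty$ with $p\ne2$, we construct $n$-point subsets of $\ell_p$ whose constant-distortion embeddings into $\ell_p^k$, linear or not, require $k\ge\exp(\exp(c\sqrt{\log\log n}))$. Hence $\ell_2$ is the only $\ell_p$ space with polylogarithmic dimension reduction. For $1<p<2$, no superlogarithmic lower bound was known. We also prove that every $n$-point subset of $\ell_1$ embeds with any sufficiently large constant distortion $D$ into $\ell_1$ of dimension $n^{O(1/D)}$. The previous bounds were linear in $n$.

## 1. Introduction

Let $k_p(n,D)$ be the least $k$ such that every $n$-point subset of $\ell_p$ embeds into $\ell_p^k$ with distortion at most $D$. The embedding may be nonlinear and may depend on the set. Johnson and Lindenstrauss [JL] proved that $k_2(n,D)=O_D(\log n)$ for $D>1$, and asked what holds in other spaces.

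Strong obstructions are known for restricted maps. Wang and Woodruff [WW] showed that, for $1\le p<2$ and large ambient dimension, an oblivious linear embedding of $d$-dimensional subspaces into $\ell_p^k$ has distortion $\Omega(d^{1/p}/\log^{2/p}k)$. Linear maps chosen for a given finite set can also need polynomial dimension [CS, LMN]. The underlying question is whether these obstructions come from the restrictions on the map or from $\ell_p$ itself.

**Previous bounds for unrestricted maps.** Fix the distortion $D>1$.

- For $1<p<2$, the best lower bound was the volume bound $\Omega(\log n)$. Naor and Ren [NR] conjectured that $O(\log n)$ dimensions do not suffice.
- For $2<p<\infty$, they proved the lower bound $\Omega\big((\log n/(\log\log n)^2)^{p/2}\big)$ [NR].
- In these two ranges, the best upper bound is $\exp(O((\log n)^{\gamma}))$, with $\gamma=2-p$ and $\gamma=1-2/p$ respectively [OAI].
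- For $p=1$, Brinkman and Charikar [BC] proved the lower bound $n^{\Omega(1/D^2)}$. The upper bounds were linear in $n$: $O(n/\varepsilon^2)$ for $D=1+\varepsilon$ [NeR], and $O(n/D)$ for large $D$ (Andoni, Naor and Neiman; see [Na]).

**New results.**

**Theorem 1.** Let $1<p<\infty$ and $p\ne2$. There is $c=c(p)>0$ such that, for all sufficiently large $n$ and all $1\le D\le\exp(c\sqrt{\log\log n})$,
$$k_p(n,D)\ \ge\ \exp\Big(\exp\big(c\sqrt{\log\log n}\,\big)\Big).$$

This bound exceeds every power of $\log n$, and in particular proves the Naor–Ren conjecture. The cases $p=1$ and $p=\infty$ are covered by [BC] and [Ma]. Therefore *$\ell_p$ has constant-distortion dimension reduction to polylogarithmic dimension if and only if $p=2$.*

**Theorem 2.** There is an absolute constant $C$ such that, for all $n\ge2$ and $D\ge C$,
$$k_1(n,D)\ \le\ C\,D\,n^{C/D}\log n .$$

So for large fixed $D$, the quantity $k_1(n,D)$ lies between $n^{\Omega(1/D^2)}$ and $n^{O(1/D)}$. We do not determine the exact exponent, nor do we close the gap between Theorem 1 and [OAI]. Both proofs are self-contained. Theorem 2 is proved in Section 6, which can be read on its own.

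**Idea of Theorem 1.** As in [WW], we test a linear map on vectors of many different sparsities. To handle nonlinear maps, all tests must lie in a tree of *low-dimensional* subspaces. On such a tree, an embedding of a finite net can be differentiated consistently (Section 4).

We work in $L_p(\Omega)$ for a very large finite vector space $\Omega$. The root subspace is spanned by the indicators of the buckets of a small family of linear hash functions. Because $p\neq 2$, the coordinates of an embedding must put substantial weight on individual buckets. A decoding argument shows that these heavy buckets are consistent, so that a coordinate behaves like evaluation at a point of $\Omega$. This behaviour persists as we move down the tree to smaller subsets of $\Omega$. At the leaves, it forces the number of coordinates to be nearly $|\Omega|$.

## 2. The construction

In Sections 2–5, $c$ and $C$ denote positive constants that depend only on $p$ and may change from line to line. Primes on exponents denote Hölder conjugates. Put $q=\max(p,p')>2$. Fix integers $s\ge3$ and $r$ with
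$$qs/2<r<(q-1)s. \tag{1}$$
They exist because $q/2<q-1$. Since $r>s$, we also have $s<(q-1)(r-1)$.

Let $v\ge2$ be an integer, let $Q\ge v^2$ be a prime power, and put $\mathbb F=\mathbb F_Q$. For $0\le j\le v$ set
$$A_j=\mathbb F^s\otimes(\mathbb F^2)^{\otimes j},\qquad B_j=(\mathbb F^2)^{\otimes(v-j)}\otimes\mathbb F^r,\qquad W=A_j\otimes B_j .$$
The space $W$ does not depend on $j$ and has dimension $a=rs2^v$. Let $e_1,\dots,e_a$ be its standard product basis.

Let $\Omega=W^*$, with the uniform probability measure. The real space $L_p(\Omega)$ is isometric to a subspace of $\ell_p$. Write $\tau_xf(y)=f(y-x)$.

For a subspace $H\subseteq W$, an *$H$-cell* is a coset of $H^\perp$ in $\Omega$. There are $|H|$ cells, each of measure $1/|H|$. Let $\chi_H$ be the indicator of $H^\perp$. If $f$ takes the constant value $f_P$ on each $H$-cell $P$, put
$$|f|_H=\Big(\sum_P|f_P|^q\Big)^{1/q}.$$

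### Two random chains

The following two chains are independent. They are finite-field analogues of tensor trains [Os].

- **Left chain.** Put $L_0=A_0$. Obtain $L_j\subseteq A_j$ from $L_{j-1}\otimes\mathbb F^2$ by passing $s$ times to a uniformly random hyperplane. Thus $\dim L_j=s$.
- **Right chain.** Put $R_v=B_v$. Obtain $R_{j-1}\subseteq B_{j-1}$ from $\mathbb F^2\otimes R_j$ by passing $r$ times to a uniformly random hyperplane. Thus $\dim R_j=r$.

For $1\le t\le a$ we also use a *$t$-pinned* right chain. Write $e_t=\alpha_j\otimes\beta_j$ with basis vectors $\alpha_j\in A_j$ and $\beta_j\in B_j$. When forming $R_{j-1}$, choose uniformly among the hyperplanes that contain $\beta_{j-1}$. This is possible because $\beta_{j-1}\in\mathbb F^2\otimes\beta_j$. The pinned chain satisfies $e_t\in A_0\otimes R_0$. Right chains are unpinned unless we say otherwise.

For every nonzero $y\in A_j^*$,
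$$\mathbb P(y|_{L_j}=0)\le j/Q\le Q^{-1/2}. \tag{2}$$
This is clear for $j=0$. For $j\ge1$, some slice $y(\,\cdot\otimes e)$ with $e\in\mathbb F^2$ is nonzero. By induction, $y$ vanishes on $L_{j-1}\otimes\mathbb F^2$ with probability at most $(j-1)/Q$. If it does not vanish there, the uniformly random subspace $L_j$ lies in its kernel with probability at most $1/Q$.

### The root space

A *left term of level $j$* is any subspace of $A_j$ that can occur in the left chain, including $L_{j-1}\otimes\mathbb F^2$ and the intermediate hyperplanes. Define *right terms of level $j$*, which are subspaces of $B_j$, in the same way. A *view* is a subspace $L\otimes R\subseteq W$, where $L$ and $R$ are left and right terms of the same level.

Let $\mathcal E\subseteq L_p(\Omega)$ be the span of the indicators of all cells of all views. This space is translation invariant. Each of the $v(r+s)$ hyperplane choices has at most $Q^{2r}$ outcomes, and each view has at most $Q^{4rs}$ cells. Therefore
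$$\dim\mathcal E\le Q^{Cv}. \tag{3}$$

For $f\in\mathcal E$, let $\|f\|_*$ be the infimum of $\sum_m|f_m|_{H_m}$ over all finite decompositions $f=\sum_m f_m$ in which each $H_m$ is a view and $f_m$ is constant on $H_m$-cells.

For a right term $R$ of level $j$, define $\psi_{j,R}=\mathbb E_{L_j}\chi_{L_j\otimes R}$. Put
$$\kappa=\psi_{v,B_v},\qquad \kappa_t=\mathbb E\,\psi_{0,R_0},$$
where the last expectation is over the $t$-pinned chain. These functions belong to $\mathcal E$ and take values in $[0,1]$. Moreover, **$\kappa_t$ is supported on $\{y:y(e_t)=0\}$.**

**Lemma 3.**

(a) For $1\le j\le v$ and every possible $R_j$, we have $\|\psi_{j-1,\mathbb F^2\otimes R_j}-\psi_{j,R_j}\|_*\le CQ^{-c}$.

(b) For every $t$, we have $\|\kappa-\kappa_t\|_*\le CvQ^{-c}$.

*Proof.* Consider a view $H=L\otimes S$ with $\dim L=s$ and $\dim S>r$. Let $R$ be uniform among $b$ distinct hyperplanes of $S$, and write $R=\ker u_R$ with $u_R\in S^*$.

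Identify the $H$-cells with the points of $L^*\otimes S^*$. Then $(L\otimes R)^\perp$ corresponds to $L^*\otimes u_R$. These subspaces have $Q^s$ elements each, and any two meet only at $0$. So $\mathbb E_R\chi_{L\otimes R}-\chi_H$ equals $1/b$ on fewer than $bQ^s$ cells and vanishes elsewhere. Hence
$$|\mathbb E_R\chi_{L\otimes R}-\chi_H|_H\le(Q^sb^{1-q})^{1/q}.$$

In a step of a right chain, pinned or not, $b\ge Q^{r-1}$. The bound is then at most $Q^{-c}$, because $s<(q-1)(r-1)$.

For a step of the left chain, with an $r$-dimensional right factor fixed, the same calculation gives $(Q^rb^{1-q})^{1/q}$ with $b\ge Q^s$. This is at most $Q^{-c}$ by (1).

Averaging and summing over $s$ left steps proves (a). For (b), use the pinned right chain and sum over all hyperplane steps in
$$L_{j-1}\otimes R_{j-1}\ \subset\ L_{j-1}\otimes\mathbb F^2\otimes R_j\ \supset\ L_j\otimes R_j,\qquad j=1,\dots,v. \qquad\square$$

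### The tree and the test vectors

For $0\le t\le a$, let $\Omega_t=\{y:y(e_1)=\dots=y(e_t)=0\}$. The cosets of $\Omega_t$ are the nodes of depth $t$ in a tree ordered by inclusion. Its root is $\Omega$, its leaves are the singletons, and it has at most $2Q^a$ nodes. To a node $V$ attach the space
$$\mathcal E_V=\operatorname{span}\{1_Uf:\ f\in\mathcal E,\ U\supseteq V\text{ a node}\}.$$
These spaces increase along each branch. We have $\mathcal E_\Omega=\mathcal E$ and $\dim\mathcal E_V\le(a+1)\dim\mathcal E$.

Define a probability measure $\mu$ on unit vectors of $\mathcal E$ as follows. First sample $H=A_0\otimes R_0$.

- If $p<2$, take $f=\sum_P\pm1_P$, with independent uniform signs on the $H$-cells.
- If $p>2$, take $f=|H|^{1/p}1_P$ for a uniformly random $H$-cell $P$.

## 3. A lower bound for compatible linear maps

**Proposition 4.** Let $D\ge1$. Suppose that linear maps $T_V:\mathcal E_V\to\ell_p^k$ satisfy

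1. $\|T_V\|\le D$ for every node $V$;
2. $\|T_{V'}|_{\mathcal E_V}-T_V\|\le Q^{-2a}$ whenever $V'$ is a child of $V$;
3. $\int\|T_\Omega f\|_p\,d\mu(f)\ge1/2$.

Then
$$(2D)^{-C}\ \le\ CavD\,Q^{-c}+D\,(k/Q^a)^{1/p}.$$

For $0\le t\le a$, define a seminorm on $\mathcal E$ by
$$[f]_t=\Bigg(\sum_{i=1}^k\ \max_{x\in\Omega}\Big|\big(T_{x+\Omega_t}\,\tau_x(1_{\Omega_t}f)\big)_i\Big|^p\Bigg)^{1/p}.$$
This makes sense because $\tau_x(1_{\Omega_t}f)=1_{x+\Omega_t}\tau_xf\in\mathcal E_{x+\Omega_t}$. We prove the proposition by bounding $[\kappa]_0$ from above and from below.

### 3.1. The upper bound

**Lemma 5.** For all $t$ and all $f\in\mathcal E$, we have $[f]_t\le D\|f\|_*$.

*Proof.* It suffices to prove $[f]_t\le D|f|_H$ when $f$ is constant on the cells of a view $H$. Put $H'=H+\operatorname{span}(e_1,\dots,e_t)$ and $g=1_{\Omega_t}f$.

The $H'$-cells are the nonempty intersections of $H$-cells with nodes of depth $t$. Therefore $g$ is constant on $H'$-cells, and $|g|_{H'}\le|f|_H$. Both $\tau_xg$ and $x+\Omega_t$ depend only on the $H'$-cell of $x$.

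If $p>2$, then $q=p$. Replace the maximum over $x$ by a sum over one representative of each $H'$-cell. This gives
$$[f]_t^p\le|H'|\,D^p\|g\|_{L_p}^p=D^p|g|_{H'}^p.$$

If $p<2$, then $q=p'$. For an $H'$-cell $P$ inside a node $V$ of depth $t$, put $z_P=T_V1_P$. Then $\sum_P\|z_P\|_p^p\le D^p$. By Hölder's inequality, the $i$th maximum is at most $|g|_{H'}^p\sum_P|z_{P,i}|^p$. Now sum over $i$. $\square$

By the support property of $\kappa_t$, we have $1_{\Omega_{t-1}}\kappa_t=1_{\Omega_t}\kappa_t$. This function has $L_p$ norm at most $1$. Using hypothesis 2, and bounding the maximum over $x$ by a sum, we get
$$\big|[\kappa_t]_{t-1}-[\kappa_t]_t\big|\le|\Omega|^{1/p}Q^{-2a}\le Q^{-a}.$$
Lemmas 3(b) and 5 now give $[\kappa]_{t-1}\le[\kappa]_t+CvDQ^{-c}$.

Finally, $1_{\Omega_a}\kappa$ is the indicator of one point, so $[\kappa]_a\le k^{1/p}DQ^{-a/p}$. Summing over $t$,
$$[\kappa]_0\le CavDQ^{-c}+D(k/Q^a)^{1/p}. \tag{4}$$

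### 3.2. Decoding

For a linear functional $\xi$ on $\mathcal E$, a function $f\in\mathcal E$ and a view $H$, write
$$M(\xi,f)=\max_x|\xi(\tau_xf)|,\qquad \xi[H]=\big(\xi(1_P)\big)_{P\text{ an }H\text{-cell}}.$$
Norms of $\xi[H]$ are taken with counting measure.

The next lemma is an agreement test in the spirit of [RS]. It says that large correlations on the hyperplanes of $S$ must come from a large correlation on $S$.

**Lemma 6.** Let $S$ be a right term of level $j$ with $\dim S>r$. Let $R$ be a uniformly random hyperplane of $S$, and let $L=L_j$. For every $\xi$,
$$\big(\mathbb E_R\,M(\xi,\psi_{j,R})^p\big)^{1/p}\le M(\xi,\psi_{j,S})+CQ^{-c}\big(\mathbb E_L\|\xi[L\otimes S]\|_2^p\big)^{1/p}.$$

*Proof.* Write $A=A_j$ and $R=\ker u_R$. Let $b\ge Q^r\ge Q^4$ be the number of hyperplanes of $S$. Let $\pi_L:A^*\otimes S^*\to L^*\otimes S^*$ be the restriction map. Regard $\xi[L\otimes S]$ as a function $g_L$ on $L^*\otimes S^*$, and write $g_L(G)$ for its sum over a set $G$.

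By definition,
$$M(\xi,\psi_{j,S})=\max_{y\in A^*\otimes S^*}|\mathbb E_L\,g_L(\pi_Ly)|.$$
Likewise, for each $R$ we can choose a coset $\Lambda_R$ of $A^*\otimes u_R$ such that
$$M(\xi,\psi_{j,R})=|\mathbb E_L\,g_L(\pi_L\Lambda_R)|.$$
Call these $b$ cosets *flats*. They do not depend on $L$. Two distinct flats share at most one point, because their direction spaces meet only at $0$. The same holds for their images under any $\pi_L$.

On each flat $\Lambda_R$, choose a *centre* $x_R$ that lies on as many flats as possible. Put
$$\Lambda_R^\circ=\Lambda_R\setminus\{x_R\},\qquad G_{R,L}=\pi_L\Lambda_R\setminus\{\pi_Lx_R\}.$$
Then
$$M(\xi,\psi_{j,R})\le M(\xi,\psi_{j,S})+\mathbb E_L|g_L(G_{R,L})|. \tag{5}$$
We bound the last term by showing that the sets $G_{R,L}$ rarely meet.

*Step 1: every point lies on at most $\sqrt{2b}$ of the sets $\Lambda_R^\circ$.* Suppose $y$ lies on $m$ of them. Their centres are distinct, since otherwise two flats would share two points. By maximality, each of these centres lies on at least $m$ flats. Two distinct points lie on at most one common flat. Inclusion–exclusion gives $b\ge m^2-\binom m2\ge m^2/2$.

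*Step 2: few pairs of these sets meet.* Write $R\sim R'$ if $R\ne R'$ and $\Lambda_R^\circ\cap\Lambda_{R'}^\circ\ne\emptyset$. Let $\rho=\mathbb P(R\sim R')$ for independent uniform hyperplanes. For four independent uniform hyperplanes $R^1,\dots,R^4$, two applications of Cauchy–Schwarz give
$$\rho^4\le\mathbb P(R^1\sim R^2\sim R^3\sim R^4\sim R^1).$$

The four normals $u_{R^m}$ are linearly dependent with probability at most $3/Q$. Suppose they are independent and the cycle occurs. The four successive differences of the intersection points sum to zero, and they lie in the independent spaces $A^*\otimes u_{R^m}$. So they all vanish. In particular, $\Lambda_{R^3}^\circ$ contains the common point of $\Lambda_{R^1}^\circ$ and $\Lambda_{R^2}^\circ$. By Step 1, this has probability at most $\sqrt{2/b}\le1/Q$. Hence $\rho\le(4/Q)^{1/4}$.

*Step 3: restriction creates few new intersections.* Put
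$$\rho_L=\mathbb P_{R,R'}\big(R\ne R'\text{ and }G_{R,L}\cap G_{R',L}\ne\emptyset\big).$$
Fix $R\ne R'$ with $R\not\sim R'$. There are two cases.

- The two flats meet. Their common point is then one of the two centres. Its image is the only common point of their images, so $G_{R,L}$ and $G_{R',L}$ are disjoint.
- The two flats are disjoint. Then $x_R-x_{R'}$ is not in $A^*\otimes\operatorname{span}(u_R,u_{R'})$, which is the annihilator of $A\otimes(R\cap R')$. So for some $w\in R\cap R'$, the functional $(x_R-x_{R'})(\,\cdot\otimes w)$ on $A$ is nonzero. The images of the flats can meet only if this functional vanishes on $L$. By (2), that has probability at most $Q^{-1/2}$.

Thus $\mathbb E_L\rho_L\le\rho+Q^{-1/2}\le CQ^{-1/4}$.

*Step 4: estimating the error.* Fix $L$, and let real numbers $\sigma_R$ satisfy $\mathbb E_R|\sigma_R|^{q'}\le1$. Since $q'<2$, we have $\sum_R\sigma_R^2\le b^{2/q'}$. Each $G_{R,L}$ has at most $Q^s$ points, and two of them share at most one point. Expand the square, and apply Hölder's inequality to the off-diagonal terms:
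$$\big\|\mathbb E_R\,\sigma_R1_{G_{R,L}}\big\|_2^2\ \le\ Q^sb^{-2/q}+\rho_L^{1/q}\ \le\ Q^{s-2r/q}+\rho_L^{1/q}=:\theta_L^2.$$
By Cauchy–Schwarz and duality,
$$\big(\mathbb E_R|g_L(G_{R,L})|^q\big)^{1/q}\le\theta_L\|g_L\|_2.$$

By (1) and Step 3, $(\mathbb E_L\theta_L^{2q})^{1/(2q)}\le CQ^{-c}$. Since $p,p'\le q$, the inequalities of Minkowski and Hölder give
$$\Big(\mathbb E_R\big(\mathbb E_L|g_L(G_{R,L})|\big)^p\Big)^{1/p}\le\mathbb E_L\big[\theta_L\|g_L\|_2\big]\le CQ^{-c}\big(\mathbb E_L\|g_L\|_2^p\big)^{1/p}.$$
Together with (5), this proves the lemma. $\square$

### 3.3. The lower bound

Let $\xi_1,\dots,\xi_k$ be the coordinates of $T_\Omega$, so that $[f]_0^p=\sum_iM(\xi_i,f)^p$. Put
$$\Phi_j=\big(\mathbb E\,[\psi_{j,R_j}]_0^p\big)^{1/p}.$$
Then
$$\Phi_0^p=\mathbb E\sum_i\|\xi_i[A_0\otimes R_0]\|_\infty^p,\qquad \Phi_v=[\kappa]_0.$$

We first bound $\Phi_0$ by a standard interpolation argument. Let $p_-=\min(p,2)$ and $p_+=\max(p,2)$. For every view $H$,
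$$\sum_i\|\xi_i[H]\|_2^p\ \le\ \sum_i\|\xi_i[H]\|_{p_-}^p\ \le\ D^p. \tag{6}$$
For $p<2$, this follows by summing $\|T_\Omega1_P\|_p^p\le D^p/|H|$ over the cells. For $p>2$, apply $T_\Omega$ to $\sum_P\pm1_P$ and use $\|z\|_2^p\le\mathbb E|\sum_P\pm z_P|^p$.

Hypothesis 3 gives
$$\mathbb E\sum_i\|\xi_i[A_0\otimes R_0]\|_{p_+}^p\ \ge\ \int\|T_\Omega f\|_p^p\,d\mu(f)\ \ge\ 2^{-p}.$$
The first inequality is an equality when $p>2$. When $p<2$, it follows from $\mathbb E|\sum_P\pm z_P|^p\le\|z\|_2^p$.

With $\vartheta=p_-/p_+<1$, we have $\|z\|_{p_+}\le\|z\|_{p_-}^{\vartheta}\|z\|_\infty^{1-\vartheta}$. Hölder's inequality therefore gives $1/2\le D^\vartheta\Phi_0^{1-\vartheta}$, so
$$\Phi_0\ge(2D)^{-C}. \tag{7}$$

Next, apply Lemma 6 to each $\xi_i$ at each of the $r$ steps from $\mathbb F^2\otimes R_j$ to $R_{j-1}$. Minkowski's inequality and (6) give
$$\Phi_{j-1}\le\big(\mathbb E\,[\psi_{j-1,\mathbb F^2\otimes R_j}]_0^p\big)^{1/p}+CDQ^{-c}.$$
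By Lemmas 3(a) and 5, the right side is at most $\Phi_j+CDQ^{-c}$. Summing over $j$ and using (7),
$$[\kappa]_0\ge(2D)^{-C}-CvDQ^{-c}.$$
Comparing this with (4) proves Proposition 4. $\square$

## 4. From an arbitrary embedding to linear maps

We smooth and then differentiate, as in proofs of Bourgain's discretization theorem; see [GNS]. To keep the derivatives compatible, each child is smoothed at a much finer scale than its parent. Non-contraction is needed only at the root, and only on average.

**Lemma 7.** Consider a rooted tree with $N$ nodes, depth $a$ and root $o$. Let its nodes index subspaces $\mathcal E_V$ of a normed space, of dimension at most $d$, that increase along each branch. Let $\mu$ be a finitely supported probability measure on unit vectors of $\mathcal E_o$. Given $\Delta\ge1$ and $0<\zeta\le1$, put
$$\varepsilon=\frac{\zeta}{(24d\Delta)^2},\qquad\eta=\varepsilon^{a+2}.$$
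There is a set $X\subseteq\bigcup_V\mathcal E_V$ with $|X|\le N(7/\eta)^d$ and the following property. If $X$ embeds into $\ell_p^k$ with distortion at most $\Delta$, then there are linear maps $T_V:\mathcal E_V\to\ell_p^k$ such that, for every node $V$ and every child $V'$ of $V$,
$$\|T_V\|\le2\Delta,\qquad\|T_{V'}|_{\mathcal E_V}-T_V\|\le\zeta,\qquad\int\|T_of\|\,d\mu(f)\ge\tfrac12 .$$

*Proof.* Let $X$ be the union of $\eta$-nets of the radius-$3$ balls of the spaces $\mathcal E_V$. The usual volume bound gives the stated size.

Scale the embedding $F$ to be non-contracting and $\Delta$-Lipschitz. Extend it to the union of these balls by composing it with a measurable nearest-point map to $X$. The extension satisfies
$$\|x-y\|-2\eta\ \le\ \|F(x)-F(y)\|\ \le\ \Delta(\|x-y\|+2\eta). \tag{8}$$

*Smoothing.* Let $B$ be the unit ball of $\mathcal E_V$. For $f\in B$, the set $B\cap(B+f)$ contains $(1-\|f\|)B$. Hence:

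$(*)$ Translation by $f$ changes the uniform density on $B$ by at most $2d\|f\|$ in $L_1$.

Let $\varphi_V$ be the convolution of two copies of the uniform density on $B/3$ with a smooth probability density supported in $B/3$. It is smooth and supported in $B$. By $(*)$, every unit vector $f\in\mathcal E_V$ satisfies
$$\|\partial_f\varphi_V\|_1\le6d,\qquad\|\partial_f^2\varphi_V\|_1\le36d^2.$$

Let $U_V$ be independent random vectors with densities $\varphi_V$. If $o=V_0,\dots,V_t=V$ is the path to $V$, define
$$F_V(x)=\mathbb E\,F\Big(x+\sum_{j=0}^t\varepsilon^{j+1}U_{V_j}\Big)\qquad(x\in\mathcal E_V,\ \|x\|<2).$$
This function is smooth and satisfies the upper bound in (8). Below, $\lambda=\varepsilon^{t+1}$, so $\eta\le\varepsilon\lambda$. We take $x,f\in\mathcal E_V$ with $\|x\|\le3/2$ and $\|f\|=1$.

*The norm bound.* On a ball of radius $\lambda$, the function $F$ differs from its value at the centre by at most $3\Delta\lambda$. Putting two derivatives on the density of $\lambda U_V$ therefore gives $\|\partial_f^2F_V\|\le108d^2\Delta/\lambda$. Taylor's formula with step $4\eta$ yields
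$$\|\partial_fF_V(x)\|\le\frac{6\eta\Delta}{4\eta}+2\eta\cdot\frac{108d^2\Delta}{\lambda}\le\Big(\frac32+216d^2\varepsilon\Big)\Delta\le2\Delta.$$

*Compatibility.* Let $V'$ be a child of $V$. Adding $\varepsilon\lambda U_{V'}$ to the argument changes $F$ by at most $3\Delta\varepsilon\lambda$. Putting one derivative on the density of $\lambda U_V$ gives
$$\|\partial_fF_{V'}(x)-\partial_fF_V(x)\|\le\frac{6d}{\lambda}\cdot3\Delta\varepsilon\lambda\le\zeta.$$

*Non-contraction at the root.* We have $\|F_o-F\|\le3\Delta\varepsilon$ pointwise. Put $h=\sqrt\varepsilon\le1/(24d\Delta)$. By (8), for $x$ in the unit ball of $\mathcal E_o$ and unit $f\in\mathcal E_o$,
$$\frac1h\int_0^h\|\partial_fF_o(x+uf)\|\,du\ \ge\ \frac{\|F_o(x+hf)-F_o(x)\|}{h}\ \ge\ 1-8\Delta h.$$
Average over $x$ uniform in that ball. By $(*)$ and the norm bound,
$$\mathbb E_x\|\partial_fF_o(x)\|\ge1-8\Delta h-4d\Delta h\ge\tfrac12.$$
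So some $x_0$ in the ball satisfies $\int\|\partial_fF_o(x_0)\|\,d\mu(f)\ge1/2$. Let $T_V$ be the derivative of $F_V$ at $x_0$. $\square$

## 5. Proof of Theorem 1

Take $Q=2^{mv}$, where the integer $m=m(p)$ is chosen below. Apply Lemma 7 to the tree and the measure of Section 2, with $\Delta=2^v$ and $\zeta=Q^{-2a}$. This gives a finite set $X\subset L_p(\Omega)$.

Suppose $X$ embeds into $\ell_p^k$ with distortion at most $2^v$. Then Proposition 4 applies with $D=2^{v+1}$. Since $a=rs2^v$, it gives
$$2^{-Cv}\le2^{Cv}Q^{-c}+2^{v+1}(k/Q^a)^{1/p},$$
with constants independent of $m$. Fix $m$ so large that the first term on the right is at most half the left side. For large $v$ we obtain
$$k\ge2^{-Cv}Q^a\ge2^{2^v}.$$

It remains to bound $|X|$. By (3), we may take $d\le(a+1)Q^{Cv}\le2^{Cv^2}$. Also $\log(1/\eta)\le2^{Cv}$ and $\log N\le2^{Cv}$. Thus $\log\log|X|\le Cv^2$.

Given a large $n$, choose $v=\lfloor c\sqrt{\log\log n}\rfloor$ with $c$ small enough that $|X|\le n$. Add arbitrary points to $X$ until it has exactly $n$ points. Decreasing $c$ gives the theorem. $\square$

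**Two consequences.** Every $k$-dimensional subspace of $L_p$ embeds linearly with distortion $2$ into $\ell_p$ of dimension at most $Ck^C$ [BLM]. Therefore Theorem 1 remains true, with a smaller $c$, when the target may be any $k$-dimensional subspace of $L_p$.

The same fact lets us apply Proposition 4 to the restrictions of a single operator. An operator on $L_p(\Omega)$ of norm at most $2^v$ that fixes $\mathcal E$ pointwise has rank at least $2^{c2^v}$, although $\dim\mathcal E\le2^{Cv^2}$. So the rank in the uniform approximation property of $L_p$ cannot be bounded by a polynomial, or even a quasi-polynomial, in the dimension.

## 6. Proof of Theorem 2

Let $X\subset\ell_1$ have $n$ points. We may assume that $X$ lies in a finite-dimensional $\ell_1$ space, since every finite subset of $\ell_1$ embeds isometrically into one. Put $H_n=\sum_{m\le n}1/m$.

We construct a random function $F:X\to\mathbb R$ with a controlled Lipschitz constant whose expected increments approximate the metric. Independent copies of $F$ will be the coordinates. The ingredients are the random partitions of [CKR, FRT] and bounded single-scale sketches in the spirit of [KOR]. We sample the sketches but *average* over the partitions, as in the Lipschitz extension method of [LN].

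### Rounding at every scale

Choose a uniformly random ordering of $X$ and an independent uniform $\beta\in[1/2,1]$. For $i\in\mathbb Z$, let $\pi_i(x)$ be the first point within distance $\beta2^i$ of $x$.

Throughout, for a pair of distinct points $x,y\in X$, write $d=\|x-y\|_1$ and $P_i=\mathbb P(\pi_i(x)\ne\pi_i(y))$. The estimate of [FRT] is
$$\sum_{i\in\mathbb Z}2^iP_i\le2H_n\,d. \tag{9}$$

Here is its proof. List the points $z_1,\dots,z_n$ by increasing distance from $\{x,y\}$. Suppose $\pi_i(x)\ne\pi_i(y)$, and let $z_m$ be the earlier of these two points in the random order. Then two independent events occur:

- $z_m$ precedes $z_1,\dots,z_{m-1}$, which has probability $1/m$;
- $\beta2^i$ lies in the interval $J_m$ with endpoints $\|z_m-x\|_1$ and $\|z_m-y\|_1$.

We have $\sum_i2^i\,\mathbb P(\beta2^i\in J_m)=2|J_m|\le2d$. Summing over $m$ proves (9).

### One sketch for each block of scales

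Fix an integer $h\ge1$ and put $K=2^h$. For each $j\in\mathbb Z$, independently, cut every coordinate axis by an independent Poisson process of rate $K^{-(j+1)}$. Give each resulting box an independent uniform value in $\{\pm K^{j+1}\}$. Let $Z_j(x)$ be the value of the box containing $x$. Then
$$\mathbb E|Z_j(x)-Z_j(y)|=K^{j+1}\big(1-e^{-d/K^{j+1}}\big). \tag{10}$$
This is at most $\min(d,K^{j+1})$. It is at least $d/2$ when $d\le K^{j+1}$.

The sets $I_j=\{i:K^{j-1}<2^{i+3}\le K^j\}$ partition $\mathbb Z$ into blocks of $h$ integers. Fix $x_0\in X$ and define
$$F_j(x)=\frac1h\sum_{i\in I_j}\mathbb E_\pi\,Z_j(\pi_i(x)),\qquad F(x)=\sum_{j\in\mathbb Z}\big(F_j(x)-F_j(x_0)\big).$$
Here $\mathbb E_\pi$ averages only over the ordering and $\beta$. The $F_j$ are therefore independent random functions of mean zero.

*Pointwise bound.* For $i\in I_j$ we have $K^{j+1}<8K^22^i$. By (9),
$$\sum_j|F_j(x)-F_j(y)|\le\frac1h\sum_j\sum_{i\in I_j}2K^{j+1}P_i\le\frac{32K^2H_n}{h}\,d. \tag{11}$$
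In particular, the series defining $F$ converges absolutely.

*Upper bound in expectation.* By (10) and the triangle inequality,
$$\mathbb E|F(x)-F(y)|\le\frac1h\sum_j\sum_{i\in I_j}P_i\,\min\big(d+2^{i+1},K^{j+1}\big).$$
By (9), the terms with $2^i\ge d$ total at most $6H_nd/h$.

The other terms lie in blocks with $K^{j-1}<8d$. In each such block they contribute at most $\min(3d,K^{j+1})$. The blocks with $K^{j+1}\le d$ contribute at most $2d$ in total, and at most five further blocks remain. Hence
$$\mathbb E|F(x)-F(y)|\le(17+6H_n/h)\,d. \tag{12}$$

*Lower bound in expectation.* Choose $j$ with $K^j\le d<K^{j+1}$. For $i\in I_j$, the map $\pi_i$ moves each point by at most $K^j/8\le d/8$. So (10) gives $\mathbb E|F_j(z)-Z_j(z)|\le d/8$ for every $z\in X$. The other blocks are independent of $F_j$ and have mean zero. By Jensen's inequality,
$$\mathbb E|F(x)-F(y)|\ \ge\ \mathbb E|F_j(x)-F_j(y)|\ \ge\ \frac d2-\frac d4=\frac d4. \tag{13}$$

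### Sampling

Take independent copies $F^{(1)},\dots,F^{(k)}$ of $F$, and map
$$x\longmapsto\frac1k\big(F^{(1)}(x),\dots,F^{(k)}(x)\big)\in\ell_1^k .$$
By (11) and (13), the variable $|F(x)-F(y)|/d$ lies in $[0,32K^2H_n/h]$ and has mean at least $1/4$. Apply the multiplicative Chernoff bound and a union bound over pairs. With $k=O(K^2(H_n/h)\log n)$, there is an outcome in which every image distance is between $1/2$ and $3/2$ times its expectation.

By (12) and (13), this embedding has distortion at most $204+72H_n/h$. For $D\ge408$, take $h=\lceil144H_n/D\rceil$. The distortion is then at most $D$, and
$$k=O(4^hD\log n)\le C\,D\,n^{C/D}\log n.\qquad\square$$
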